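\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\comp}{\operatorname{comp}}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title{Exact Simulation of Diffusion Processes\\ by Free-Knot Splines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an algorithm that simulates systems of stochastic
differential equations without discretization error. It samples the
solution exactly at random knots, and it returns a spline that is
uniformly within a prescribed distance $\ve$ of the trajectory with
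probability one. The diffusion matrix is nondegenerate and H\"older
continuous, and the drift is merely measurable. Under growth conditions
the expected cost has the optimal order $\ve^{-2}$, and
$\ve^{-1/(s+1/2)}$ for $s$-fold integrated diffusions. In particular,
multivariate diffusions can be sampled exactly in finite expected time.
\end{abstract}

\section{Introduction}

Let $X$ be the solution of a stochastic differential equation in
$\RR^d$ on the unit interval. A numerical method replaces a trajectory
of $X$ by a finitely described object, typically a spline
\[
\varphi=\sum_{j=1}^k \ind_{]t_{j-1},t_j]}\cdot\pi_j
\]
with knots $0=t_0<\dots<t_k=1$ and $\RR^d$-valued polynomials $\pi_j$
of degree at most $r$. The knots and their number may depend on the
trajectory. Creutzig, M\"uller-Gronbach, and Ritter \cite{CMR}
determined the accuracy that such splines permit. With $k$ pieces on
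average, the least mean error in the supremum norm has order $k^{-1/2}$
for scalar diffusions. For the $s$-fold integrated Wiener process and
$r\ge s$ the order is $k^{-(s+1/2)}$, as first shown in \cite{KP}.

These results limit every numerical method, but they leave open what a
method can achieve. The optimal splines in \cite{CMR} are functions of
the exact trajectory, which is not available. Methods that evaluate the
driving Wiener process at finitely many points lose a factor
$(\ln k)^{1/2}$, see \cite{MG}.

We show that the optimal orders can be attained by an algorithm, for
systems of equations, and with a sure error bound in place of a mean
one. We say that a randomized algorithm \emph{simulates $X$ with
tolerance} $\ve$ if it returns a spline $\Xh$ that can be coupled with
$X$ such that
\[
\sup_{0<t\le1}|X(t)-\Xh(t)|\le\ve\qquad\text{almost surely}.
\]
This is also known as $\ve$-strong simulation \cite{BPR}. An algorithm
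\emph{samples $X(1)$ exactly} if its output has precisely the
distribution of $X(1)$. Our algorithm does both.

We use the real number model. Arithmetic operations, comparisons,
elementary functions, uniform random numbers, and evaluations of the
data of the equation are available at unit cost. By $\comp_r(X,\ve)$ we
denote the infimum of the expected cost of all algorithms that simulate
$X$ with tolerance $\ve$ by splines of degree at most $r$.

\section{Main Results}

Fix $d\in\NN$, $s\in\NN_0$, and $0<\alpha\le1$, and put
\[
n=(s+1)\cdot d,\qquad \beta=s+1/2.
\]
We write $x\in\RR^n$ as $x=(x_0,\dots,x_s)$ with $x_i\in\RR^d$, and we
put $Fx=(x_1,\dots,x_s,0)$. By $|\cdot|$ we denote the Euclidean norm of
vectors and the Frobenius norm of matrices, and by $\|\cdot\|$ the
operator norm. Furthermore, $[t,x]=\max(|t|^{1/2},|x|)$.

Let $D\subseteq\RR^n$ be open. We study the first block $X=Y_0$ of a
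solution $Y=(Y_0,\dots,Y_s)$ of
\begin{equation}\label{sde}
\begin{aligned}
dY_i(t)&=Y_{i+1}(t)\,dt,\qquad 0\le i<s,\\
dY_s(t)&=a(t,Y(t))\,dt+b(t,Y(t))\,dW(t)
\end{aligned}
\end{equation}
with a deterministic initial value in $D$ and a $d$-dimensional Wiener
process $W$. For $s=0$ this is a general It\^o diffusion. The case $s=1$
includes Langevin equations with state-dependent noise, and $a=0$,
$b=I$ gives the $s$-fold integrated Wiener process. The Borel functions
$a:[0,1]\times D\to\RR^d$ and $b:[0,1]\times D\to\RR^{d\times d}$ are
subject to the following conditions, where $\Sigma=bb^\top$.
\begin{itemize}
\item[(A1)] $b$ is invertible, and $a$, $b$, and $b^{-1}$ are bounded on
compact sets.
\item[(A2)] On compact sets, $\Sigma$ is H\"older continuous of order
$\alpha$ with respect to $[\cdot,\cdot]$.
\item[(A3)] $Y$ is a weak solution of \eqref{sde} on $[0,1]$ with values
in $D$.
\end{itemize}
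By (A1) and (A2) there is a continuous function $M:D\to[1,\infty[$ with
the following properties for every $x\in D$. The closed ball $U(x)$ with
center $x$ and radius $1/M(x)$ lies in $D$, we have $|Fx|\le M(x)$, and
\begin{equation}\label{M}
|a|,\,|b|,\,|b^{-1}|\le M(x),\qquad
\|\Sigma(t,y)-\Sigma(t',y')\|\le M(x)\cdot[t-t',y-y']^\alpha
\end{equation}
on $[0,1]\times U(x)$. Our algorithm uses $\alpha$ and values of $a$,
$b$, and $M$, but no derivatives. Its cost is governed by the random
variable
\[
\Lambda_\ve=\sup_{0\le t\le1}M(Y(t))^{8/\alpha}
+\ve^{-1/\beta}\cdot\int_0^1|b(t,Y(t))|^{1/\beta}\,dt .
\]

\begin{Thm}\label{main}
Assume {\rm(A1)--(A3)}, and let $0<\ve\le\infty$. The algorithm of
Section~\ref{upper} terminates almost surely. It returns knots
$0=T_0<\dots<T_\nu=1$ and vectors $\eta_0,\dots,\eta_\nu\in D$. Its run
can be coupled with $Y$ such that the following holds.
\begin{itemize}
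\item[(i)] Almost surely, $\eta_j=Y(T_j)$ for $j=0,\dots,\nu$.
\item[(ii)] Almost surely, the spline
\[
\Xh(t)=\sum_{i=0}^s \eta_{j-1,i}\cdot\frac{(t-T_{j-1})^i}{i!},
\qquad t\in\left]T_{j-1},T_j\right],
\]
satisfies $\sup_{0<t\le1}|X(t)-\Xh(t)|\le\ve$.
\item[(iii)] For every $v>0$,
\[
\PP\bigl(\cost>C\cdot(\Lambda_\ve+v)\bigr)\le e^{-v}.
\]
Here $C=(c\cdot n/\alpha)^{c/\alpha}$ with an absolute constant $c$.
\end{itemize}
\end{Thm}

The dependence on $\ve$ is best possible. The following lower bound is
the counterpart, in the present setting, of those in \cite{CMR,KP}.

\begin{Thm}\label{low}
Assume {\rm(A1)--(A3)}, and let $r\in\NN_0$. There are $c,\ve_0>0$ with
the following property for $0<\ve\le\ve_0$. Every random spline of
degree at most $r$ that is almost surely within uniform distance $\ve$
of $X$ has at least $c\cdot\ve^{-1/\beta}$ pieces on average.
\end{Thm}

We write $f(\ve)\asymp g(\ve)$ if the ratio stays between two positive
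constants for all small $\ve>0$.

\begin{Cor}\label{cor}
Assume {\rm(A1)--(A3)} with $D=\RR^n$. Suppose that $a$ and $b$ grow at
most linearly and that $M$ grows at most polynomially. Then $Y(1)$ can
be sampled exactly at a cost with finite moments of all orders, and
\[
\comp_r(X,\ve)\asymp\ve^{-1/(s+1/2)}
\]
for every $r\ge s$.
\end{Cor}

For instance, let $s=0$, and let \eqref{M} hold on $[0,1]\times\RR^d$
with a constant $M$. Then an exact sample of $X(1)$ is obtained with
$\ve=\infty$. Its cost has exponential tails, and for fixed $\alpha$ the
expected cost is polynomial in $d$ and $M$. Averaging independent
samples gives root mean square error of order $N^{-1/2}$ at expected
cost $N$ for $\EE f(X(1))$, whenever $f(X(1))$ is square-integrable.

We compare these results with earlier work. Exact sampling of diffusions
was introduced by Beskos and Roberts \cite{BR}. It was extended in
\cite{CH,PJR}, and the latter paper also treats simulation with a
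prescribed tolerance. These methods rest on Girsanov's theorem. They
need a transformation to an equation with unit diffusion matrix and
gradient drift, which in general exists only for $d=1$. For general
systems with smooth coefficients, Blanchet, Chen, and Dong \cite{BCD}
use rough paths to achieve tolerance $\ve$ at a cost of order
$\ve^{-2-\delta}$, for any $\delta>0$ and with a random constant.
Building on this, Blanchet and Zhang \cite{BZ} gave the first exact
sampler for multivariate diffusions, but its expected running time is
infinite. To our knowledge, neither a finite expected running time nor
the order $\ve^{-2}$ has been obtained before for general elliptic
systems, even with smooth coefficients. Schemes with free knots or with
steps given by exit times are studied in \cite{MT,S1,S2}. They have a
discretization error, which is controlled in the mean.

Our starting point is Levi's parametrix method, see \cite{Fr}, in the
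form based on It\^o's formula that is used in \cite{BP,Me}. The
parametrix series has terms of both signs. It therefore yields unbiased
estimators of expectations, see \cite{AK,BK}, but no samples. We replace
the Gaussian kernel by an explicit subsolution with bounded support.
Then all terms of the series are nonnegative, and the series can be
sampled by rejection. A killing rate that explodes at the boundary of a
ball confines the trajectory between consecutive knots. Levi functions
with bounded support and a nonnegative defect were used before by
Ermakov, Nekrutkin, and Sipin \cite{ENS}, who construct random walks
for boundary value problems with smooth coefficients.

We point out three limitations. First, the constants in our
construction are explicit but very large, and we have not tried to
optimize them. Second, the algorithm generates a trajectory for one
given tolerance. It does not take a path of $W$ as an input, and, unlike
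\cite{BCD}, it does not refine its output afterwards. Third, we need $b$
to be invertible throughout $D$, which is not required in
\cite{BCD,CMR}. Some nondegeneracy is necessary for exact sampling,
since for $b=0$ an exact sampler would compute $\int_0^1a(t)\,dt$ from
finitely many values of $a$.

\section{A Nonnegative Parametrix}\label{para}

This section is deterministic. Let $B$ be the open unit ball in $\RR^n$,
and put
\[
m=(s+1)^2\cdot d,\qquad \gamma=\alpha/8,\qquad
h=\bigl(\gamma^4/(100\,m^3)\bigr)^{2/\gamma}.
\]
For $0<u\le h$ we write $\ell=m\cdot\ln(1/u)$, so that $\ell\ge m$.
Since $\ln(1/u)\le 6/(e\gamma)\cdot u^{-\gamma/6}$, we have
\begin{equation}\label{small}
9\,\ell^3u^\gamma\le\gamma,\qquad\text{and in particular}\qquad
h\le h^\gamma\le1/72.
\end{equation}

Here and in Section~\ref{ball} we consider coefficients on
$[0,h]\times B$ that are normalized by
\begin{equation}\label{N}
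|a|\le1,\qquad\Sigma(0,0)=I,\qquad
\|\Sigma(t,z)-\Sigma(t',y)\|\le\frac1{8n}\cdot[t-t',z-y]^\alpha .
\end{equation}
The eigenvalues of $\Sigma$ then differ from one by at most $1/(8n)$.
Hence $\|\Sigma\|\le9/8$, $\|\Sigma^{-1}\|\le8/7$, and
$(\det\Sigma)^{s+1}\ge7/8$. Let $\nabla_s$ denote the gradient with
respect to the last block $z_s$. The generator of \eqref{sde} is
\[
L_t=\langle Fz,\nabla\rangle+\langle a(t,z),\nabla_s\rangle
+\tfrac12\tr\bigl(\Sigma(t,z)\nabla_s^2\bigr).
\]
We will use the killing rate
\[
\kappa(z)=(1-|z|)^{-4},\qquad z\in B.
\]

Put $e(u)=(u^s/s!,\dots,u,1)^\top$ and
$C_u=\int_0^ue(v)e(v)^\top\,dv$. For $a=0$ and constant $\Sigma$, the
transition law of \eqref{sde} over time $u$ from $z$ is normal with mean
$e^{uF}z$ and covariance $C_u\otimes\Sigma$. We have
\begin{equation}\label{scal}
C_u=\Delta_uC_1\Delta_u,\qquad
\Delta_u=\operatorname{diag}(u^{s+1/2},\dots,u^{3/2},u^{1/2}).
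\end{equation}
Thus $\det C_u=u^{(s+1)^2}\det C_1$, and logarithmic differentiation
gives
\begin{equation}\label{eCe}
e(u)^\top C_u^{-1}e(u)=(s+1)^2/u .
\end{equation}
Moreover, $\tr C_u\le 3u/2$ for $u\le1$.

Let $0\le t<t'\le h$, $y\in B$, and $z\in\RR^n$. We freeze the diffusion
matrix at the terminal point $(t',y)$ and put
\begin{gather*}
u=t'-t,\qquad \delta=y-e^{uF}z,\qquad V=C_u\otimes\Sigma(t',y),\qquad
\chi=\delta^\top V^{-1}\delta,\\
\psi=\tfrac12\,u^{-m/2}\cdot(\det\Sigma(t',y))^{-(s+1)/2}\cdot
\exp\bigl(-\chi/2-\kappa(y)u-u^\gamma\bigr).
\end{gather*}
With $c_0=2\,(2\pi)^{-n/2}(\det C_1)^{-d/2}$, the function $c_0\psi$ is
the frozen transition density, multiplied by
$\exp(-\kappa(y)u-u^\gamma)$. We truncate it by means of
\[
\Psi(x)=(x-1)_+^3/x^2,\qquad x>0.
\]
This function is twice continuously differentiable, it vanishes on
$]0,1]$, and $\Psi(x)/x\to1$ as $x\to\infty$. For $x\ge1$ we have
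$\Psi'(x)=(x-1)^2(x+2)/x^3$ and $\Psi''(x)=6(x-1)/x^4$. Therefore
\begin{equation}\label{Psi}
0\le\Psi'\le1,\qquad 0\le x^2\Psi''(x)\le3/2,\qquad
0\le x\Psi'(x)-\Psi(x)\le3 .
\end{equation}
We define
\[
G(t,z;t',y)=c_0\cdot\Psi(\psi),\qquad
K(t,z;t',y)=\bigl(\partial_t+L_t-\kappa(z)\bigr)G(t,z;t',y),
\]
where $L_t$ acts on $z\in B$. Both kernels are zero for $y\notin B$.

To compute $K$, put
\[
w=(e(u)\otimes I)^\top V^{-1}\delta,\qquad
H=(e(u)\otimes I)^\top V^{-1}(e(u)\otimes I)
=\frac{(s+1)^2}{u}\cdot\Sigma(t',y)^{-1},
\]
see \eqref{eCe}. Then $\nabla_s\psi=\psi w$ and
$\nabla_s^2\psi=\psi\,(ww^\top-H)$. The frozen transition density solves
the frozen backward equation. Hence
$(\partial_t+L_t-\kappa(z))\psi=\psi\cdot(\gamma u^{\gamma-1}+R)$ with
\[
R=\tfrac12\tr\bigl((\Sigma(t,z)-\Sigma(t',y))(ww^\top-H)\bigr)
+\langle a(t,z),w\rangle+\kappa(y)-\kappa(z),
\]
and the chain rule yields
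\begin{equation}\label{K}
\begin{aligned}
K/c_0={}&\Psi'(\psi)\,\psi\cdot(\gamma u^{\gamma-1}+R)
+\tfrac12\,\psi^2\Psi''(\psi)\cdot w^\top\Sigma(t,z)w\\
&+\kappa(z)\cdot\bigl(\psi\Psi'(\psi)-\Psi(\psi)\bigr).
\end{aligned}
\end{equation}
In particular, $G$ and $K$ can be computed from $a(t,z)$, $b(t,z)$, and
$b(t',y)$ with $O(n^3)$ operations.

Finally, put $\sigma^2=1+2/n$, and let $g_u(z,\cdot)$ be the normal
density with mean $e^{uF}z$ and covariance $\sigma^2\,C_u\otimes I$.
The following lemma is the key to our results.

\begin{Lem}\label{kernel}
Let $0\le t<t'\le h$ and $y\in B$.
\begin{itemize}
\item[(i)] If $z\in\RR^n$ and $\psi>1$, then $|z-y|\le(1-|y|)/8$ and
$\kappa(y)\le2\kappa(z)$.
\item[(ii)] For every $z\in B$,
\[
0\le G(t,z;t',y)\le3\,g_u(z,y),\qquad
0\le K(t,z;t',y)\le9\gamma u^{\gamma-1}\cdot g_u(z,y).
\]
\end{itemize}
\end{Lem}

\begin{proof}
Suppose that $\psi>1$. Since
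$\psi\le u^{-m/2}\exp(-\chi/2-\kappa(y)u)$, we get
\begin{equation}\label{supp}
\chi\le\ell,\qquad\kappa(y)\le\ell/(2u).
\end{equation}
Thus $|\delta|^2\le\|V\|\cdot\chi\le2u\ell$. From
$z=e^{-uF}(y-\delta)$, $\|F\|\le1$, and $u\le1/72$ we obtain
\[
|z-y|\le e^u-1+e^u\cdot(2u\ell)^{1/2}\le2\,(u\ell)^{1/2}.
\]
By \eqref{supp} and \eqref{small}, the ratio $q=|z-y|/(1-|y|)$ satisfies
\[
q=|z-y|\cdot\kappa(y)^{1/4}\le2u^{1/4}\ell\le1/8 .
\]
Now $(1+q)^{-4}\le\kappa(z)/\kappa(y)\le(1-q)^{-4}$. This proves (i),
and it also gives $\kappa(z)\le2\kappa(y)\le\ell/u$ as well as
\[
|\kappa(z)-\kappa(y)|\le6q\cdot\kappa(y)\le6\,\ell^2u^{-3/4}.
\]

The Cauchy--Schwarz inequality yields $|w|^2\le\|H\|\cdot\chi$. Since
$(s+1)^2\le m\le\ell$, both $|w|^2$ and $\tr H$ are at most
$8/7\cdot\ell^2/u$. Furthermore,
$\|\Sigma(t,z)-\Sigma(t',y)\|\le\ell u^{\alpha/2}/4$ by \eqref{N}.
Hence
\[
|R|\le\ell^3u^{\alpha/2-1}+2\ell u^{-1/2}+6\,\ell^2u^{-3/4}
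\le9\,\ell^3u^{2\gamma-1}\le\gamma u^{\gamma-1},
\]
where we have used $2\gamma=\alpha/4\le1/4$ and \eqref{small}. So all
three terms in \eqref{K} are nonnegative. They vanish if $\psi\le1$.
By \eqref{Psi} we conclude that
\begin{equation}\label{Kb}
0\le K\le2\gamma u^{\gamma-1}\cdot c_0\psi
+4\,\ell^2u^{-1}\cdot c_0\ind_{\{\psi>1\}}
\end{equation}
for every $z\in B$.

It remains to compare with
\[
g_u(z,y)=\tfrac12\,c_0\,\sigma^{-n}u^{-m/2}\cdot
\exp\bigl(-\chi_0/(2\sigma^2)\bigr),\qquad
\chi_0=\delta^\top(C_u\otimes I)^{-1}\delta .
\]
Put $\omega=1-1/(2m)$. We have $\sigma^n\le e$, and
$\omega\sigma^2\ge1+1/(8n)$ implies $\omega\chi\ge\chi_0/\sigma^2$.
Therefore
\[
c_0\psi\le(8/7)^{1/2}\,e\cdot g_u\le3\,g_u,\qquad
c_0\ind_{\{\psi>1\}}\le c_0\psi^\omega\le2e\,u^{1/4}g_u\le6\,u^{1/4}g_u .
\]
The bound for $G$ follows from $\Psi(x)\le x$. The bound for $K$ follows
from \eqref{Kb}, since $24\,\ell^2u^{1/4}\le3\gamma u^\gamma$ by
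\eqref{small}.
\end{proof}

\begin{Lem}\label{delta}
Let $0<t'\le h$, and let $f$ be continuous with compact support in $B$.
If $z(u)\to z\in B$ as $u\to0$, then
\[
\lim_{u\to0}\int G(t'-u,z(u);t',y)\,f(y)\,dy=f(z).
\]
\end{Lem}

\begin{proof}
Substitute $y=e^{uF}z(u)+(\Delta_u\otimes I)\,x$, which has Jacobian
$u^{m/2}$. For fixed $x$ we have $y\to z$. By \eqref{scal} and the
continuity of $\Sigma$ and $\kappa$, the function $u^{m/2}c_0\psi$
converges to the centered normal density with covariance
$C_1\otimes\Sigma(t',z)$ at $x$. In particular $\psi\to\infty$, so that
$u^{m/2}G$ has the same limit. By Lemma~\ref{kernel}.(ii), $u^{m/2}G$ is
dominated by $3\,g_1(0,x)$.
\end{proof}

\section{Exact Simulation in the Unit Ball}\label{ball}

Let $Z$ be a continuous process on $[0,h]$ with $Z(0)=0$. Let $\zeta$ be
its exit time from $B$, with $\zeta=\infty$ if there is no exit. We
assume that, up to time $\zeta$, the process $Z$ is a weak solution of
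\eqref{sde} with coefficients that satisfy \eqref{N}. Put
\[
A(t)=\int_0^t\kappa(Z(v))\,dv
\]
for $t<\zeta$, and $A(t)=\infty$ for $t\ge\zeta$. Let $\mathcal E$ be a
standard exponential random variable that is independent of $Z$, and
define
\begin{equation}\label{theta}
\theta=\min\bigl(h,\ \inf\{t:A(t)\ge\mathcal E\}\bigr).
\end{equation}
Our goal is to sample $(\theta,Z(\theta))$. Consider the
subprobability measures on $B$ given by
\[
\mu_t(dy)=\EE\bigl(e^{-A(t)}\cdot\ind_{\{Z(t)\in dy\}}\bigr).
\]

\begin{Lem}\label{kill}
If $\zeta\le h$, then $A(t)\to\infty$ as $t\uparrow\zeta$, almost
surely. Hence $0<\theta<\zeta$ almost surely, and every bounded Borel
function $f$ satisfies
\[
\EE f(\theta,Z(\theta))=\int f(h,y)\,\mu_h(dy)
+\int_0^h\!\!\int f(t,y)\,\kappa(y)\,\mu_t(dy)\,dt .
\]
\end{Lem}

\begin{proof}
The process $Z$, stopped at $\zeta$, has bounded drift and diffusion
coefficients. By Kolmogorov's criterion its paths are H\"older
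continuous of order $1/3$. If $\zeta\le h$, then
$1-|Z(t)|\le|Z(\zeta)-Z(t)|$ for $t<\zeta$. So $\kappa(Z(t))$ is at
least a positive multiple of $(\zeta-t)^{-4/3}$, which is not
integrable. Given $Z$, the time $\theta$ therefore has mass $e^{-A(h)}$
at $h$ and density $\kappa(Z(t))\cdot e^{-A(t)}$ on
$]0,\min(h,\zeta)[$.
\end{proof}

For $0<t\le h$ we define nonnegative functions by
\[
p_0(t,y)=G(0,0;t,y),\qquad
p_{k+1}(t,y)=\int_0^t\!\!\int_Bp_k(v,z)\,K(v,z;t,y)\,dz\,dv .
\]

\begin{Prop}\label{series}
For $0<t\le h$, the measure $\mu_t$ has the density
$\sum_{k=0}^\infty p_k(t,\cdot)$.
\end{Prop}

\begin{proof}
Fix $y\in B$ and $0<u<t$. On $[0,t-u]\times\RR^n$ the function
$(v,z)\mapsto G(v,z;t,y)$ is of class $C^{1,2}$. By
Lemma~\ref{kernel}.(i) it vanishes for $z$ outside a compact subset of
$B$. Apply It\^o's formula to $e^{-A(v)}\cdot G(v,Z(v);t,y)$ up to the
exit time from the ball of radius $1-1/j$. The stochastic integral has a
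bounded integrand, and for large $j$ the function $G$ vanishes at the
exit position. Since $K\ge0$, we may let $j$ tend to infinity to get
\[
\EE\bigl(e^{-A(t-u)}\,G(t-u,Z(t-u);t,y)\bigr)
=p_0(t,y)+\int_0^{t-u}\!\!\int K(v,z;t,y)\,\mu_v(dz)\,dv .
\]

Integrate with respect to $f(y)\,dy$, where $f\ge0$ is continuous with
compact support in $B$, and let $u$ tend to zero. On the left-hand side,
the random variable under the expectation is then bounded by $3\sup f$.
It tends to $e^{-A(t)}f(Z(t))$ if $t<\zeta$, by Lemma~\ref{delta}, and
to zero otherwise, by Lemma~\ref{kill}. On the right-hand side we have
monotone convergence. Hence
\[
\mu_t(dy)=\Bigl(p_0(t,y)+\int_0^t\!\!\int K(v,z;t,y)\,\mu_v(dz)\,dv\Bigr)\,dy .
\]
We iterate this identity. By Lemma~\ref{kernel}.(ii), the remainder
after $k$ steps has total mass at most $(9h^\gamma)^k\le8^{-k}$.
\end{proof}

The following \emph{trial} proposes one term of this series together
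with all of its integration variables. All random choices are
independent.
\begin{enumerate}
\item Draw $N\in\NN_0$ with $\PP(N=k)=2^{-k-1}$ and a fair bit $J$. Draw
$U_1,\dots,U_N$ with density $\gamma h^{-\gamma}u^{\gamma-1}$ on
$]0,h[$.
\item If $J=1$, put $U_0=h-U_1-\dots-U_N$. If $J=0$, draw $U_0$
uniformly from $]0,h[$. Put $S_i=U_0+\dots+U_i$. Reject if $U_0\le0$ or
$S_N>h$.
\item Put $\xi_{-1}=0$, and draw $\xi_i$ with density
$g_{U_i}(\xi_{i-1},\cdot)$ for $i=0,\dots,N$. Reject if some $\xi_i$ is
not in $B$.
\item Accept $(S_N,\xi_N)$ with probability
\[
P=\frac{2^N}{3}\cdot\bigl(h\,\kappa(\xi_N)\bigr)^{1-J}\cdot
\frac{G(0,0;S_0,\xi_0)}{g_{U_0}(0,\xi_0)}\cdot
\prod_{i=1}^N\frac{h^\gamma\,K(S_{i-1},\xi_{i-1};S_i,\xi_i)}
{\gamma U_i^{\gamma-1}\,g_{U_i}(\xi_{i-1},\xi_i)} .
\]
\end{enumerate}
We put $P=0$ if the trial is rejected in step 2 or 3. A trial costs
$O((N+1)\cdot n^3)$.

\begin{Prop}\label{trial}
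We have $0\le P\le1$. A trial is accepted with probability $1/12$, and
given acceptance its output is distributed as $(\theta,Z(\theta))$.
Moreover, $\PP(\theta=h)\ge5/6$.
\end{Prop}

\begin{proof}
If $P\neq0$, then Lemma~\ref{kernel}.(i) applies to each of the $N+1$
kernels, so that $\kappa(\xi_N)\le2^{N+1}\kappa(0)=2^{N+1}$. By
Lemma~\ref{kernel}.(ii) and \eqref{small},
\begin{equation}\label{P}
0\le P\le(36\,h^\gamma)^N\cdot(2h)^{1-J}\le(2h)^{1-J}\le1 .
\end{equation}

Each value of $(N,J)$ with $N=k$ has probability $2^{-k-2}$, and the
densities used in steps 1--3 cancel against the corresponding factors of
$P$. Hence, for bounded Borel functions $f$,
\begin{align*}
12\cdot\EE\bigl(P\cdot f(S_N,\xi_N)\cdot\ind_{\{N=k,\,J=1\}}\bigr)
&=\int_Bf(h,y)\,p_k(h,y)\,dy,\\
12\cdot\EE\bigl(P\cdot f(S_N,\xi_N)\cdot\ind_{\{N=k,\,J=0\}}\bigr)
&=\int_0^h\!\!\int_Bf(t,y)\,\kappa(y)\,p_k(t,y)\,dy\,dt .
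\end{align*}
Summing over $k$ and using Proposition~\ref{series} and
Lemma~\ref{kill}, we obtain
\[
12\cdot\EE\bigl(P\cdot f(S_N,\xi_N)\bigr)=\EE f(\theta,Z(\theta)).
\]
This identifies the acceptance probability, by taking $f=1$, and the law
of the output. Finally, \eqref{P} gives
$\PP(\theta<h)=12\cdot\EE(P\cdot\ind_{\{J=0\}})\le12h\le1/6$.
\end{proof}

\section{Simulation of Diffusion Processes}

We return to equation \eqref{sde} under the assumptions (A1)--(A3).

\subsection{Upper Bounds}\label{upper}

We first reduce a short piece of the trajectory to the situation of
Section~\ref{ball}. Put
\[
\rho(x)=\bigl(24\,n\cdot M(x)^4\bigr)^{-1/\alpha}.
\]
Let $(t,x)\in[0,1[\,\times D$, and let $0<\varrho\le\rho(x)$ with
$t+\varrho^2h\le1$. Write $b_0=b(t,x)$, and define
\[
\Theta(u,z)=\Bigl(t+\varrho^2u,\ e^{\varrho^2uF}x+
\bigl(\varrho^{2(s-i)+1}\,b_0z_i\bigr)_{i=0,\dots,s}\Bigr)
\]
for $0\le u\le h$ and $z\in\RR^n$. Suppose that $Y(t)=x$, and define $Z$
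by
\begin{equation}\label{resc}
\bigl(t+\varrho^2u,\ Y(t+\varrho^2u)\bigr)=\Theta(u,Z(u)).
\end{equation}
By Brownian scaling, $Z$ starts at zero and solves \eqref{sde} with the
coefficients
\begin{equation}\label{tilde}
\tilde a=\varrho\cdot b_0^{-1}\,(a\circ\Theta),\qquad
\tilde b=b_0^{-1}\,(b\circ\Theta).
\end{equation}

\begin{Lem}\label{norm}
The map $\Theta$ takes $[0,h]\times B$ into $[0,1]\times U(x)$, and the
coefficients \eqref{tilde} satisfy \eqref{N}.
\end{Lem}

\begin{proof}
Write $M=M(x)$. For $v,v'\in[0,h]$ we have
$|e^{vF}x-e^{v'F}x|\le2M\,|v-v'|$, since $|Fx|\le M$. Together with
$\varrho\le1$ and $|b_0|\le M$ this gives
\[
\bigl[\Theta(u,z)-\Theta(u',z')\bigr]\le3\varrho M\cdot[u-u',z-z'] .
\]
As $\Theta(0,0)=(t,x)$ and $3\varrho M\le1/M$, the first claim follows.
By \eqref{M} we have $|\tilde a|\le\varrho M^2\le1$. The matrix
$\tilde b\tilde b^\top$ equals $I$ at $(0,0)$, and its H\"older constant
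is at most $M^3(3\varrho M)^\alpha\le3M^4\varrho^\alpha\le1/(8n)$.
\end{proof}

The algorithm starts with $T_0=0$ and $\eta_0=Y(0)$. As long as $T_j<1$,
it performs the following \emph{step} with $(t,x)=(T_j,\eta_j)$.
\begin{enumerate}
\item Put
\[
\varrho_j=\min\Bigl(\rho(x),\ \bigl(\ve/|b(t,x)|\bigr)^{1/(2\beta)},\
\bigl((1-t)/h\bigr)^{1/2}\Bigr),
\]
and define $\Theta$, $\tilde a$, and $\tilde b$ with
$\varrho=\varrho_j$.
\item Perform independent trials for the coefficients $\tilde a$ and
$\tilde b$ until a pair $(S,\xi)$ is accepted.
\item Put $(T_{j+1},\eta_{j+1})=\Theta(S,\xi)$.
\end{enumerate}
The step is called \emph{full} if $S=h$, that is, if
$T_{j+1}-T_j=h\varrho_j^2$.

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the coupling. Let $\mathcal E_0,\mathcal E_1,\dots$ be
independent standard exponential variables that are independent of $Y$.
Put $T_0'=0$. If $T_j'<1$, define $\varrho$ as in the algorithm and $Z$
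by \eqref{resc}, both with $(t,x)=(T_j',Y(T_j'))$. Define $\theta$ by
\eqref{theta} with $\mathcal E=\mathcal E_j$, and put
$T_{j+1}'=T_j'+\varrho^2\theta$. If $T_j'=1$, put $T_{j+1}'=1$.

Given $\mathcal E_0,\dots,\mathcal E_{j-1}$, the time $T_j'$ is a
stopping time of $Y$. A weak solution remains a weak solution when it is
conditioned on the past of a stopping time and restarted, see
\cite[Sec.~6.1]{SV}. So, conditionally on these variables and on $Y$ up
to time $T_j'$, Lemma~\ref{norm} shows that $Z$ and $\mathcal E_j$
satisfy the assumptions of Section~\ref{ball}. By
Proposition~\ref{trial}, the sequence $(T_j',Y(T_j'))_j$ is a Markov
chain with the same transition law as $(T_j,\eta_j)_j$, where the latter
is continued as a constant after termination. By the transfer theorem
\cite[Thm.~6.10]{Ka}, we may realize $Y$, the variables $\mathcal E_j$,
and the entire run of the algorithm on one probability space such that
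the two sequences coincide. This gives (i).

By Lemma~\ref{kill}, $Z$ stays in $B$ during each step. The first block
of $e^{(t-T_j)F}\eta_j$ is $\Xh(t)$. Hence \eqref{resc} yields
\[
|X(t)-\Xh(t)|\le\varrho_j^{2\beta}\cdot|b(T_j,\eta_j)|\le\ve
\]
for $t\in\left]T_j,T_{j+1}\right]$, which gives (ii).

It remains to prove termination and (iii). We count the full steps
according to the term at which the minimum in the definition of
$\varrho_j$ is attained. A full step of the first kind has length
$h\rho(\eta_j)^2$, so there are at most
$h^{-1}(24n)^{2/\alpha}\cdot\sup_tM(Y(t))^{8/\alpha}$ of them. During
any step, \eqref{N} implies that
$\Sigma(t,Y(t))-7/8\cdot\Sigma(T_j,\eta_j)$ is nonnegative definite.
Since $|b|^2=\tr\Sigma$, a full step of the second kind satisfies
\[
\ve^{-1/\beta}\cdot\int_{T_j}^{T_{j+1}}|b(t,Y(t))|^{1/\beta}\,dt\ge
7/8\cdot h .
\]
A full step of the third kind ends at time one. As $\Lambda_\ve\ge1$,
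the total number of full steps is at most
\[
2\,h^{-1}(24n)^{2/\alpha}\cdot\Lambda_\ve ,
\]
which is finite by (A3).

Let $\Gamma_j$ be the sum of $N+1$ over all trials of the $j$th step,
and let $I_j$ indicate that this step is full. Put $\Gamma_j=I_j=0$
after termination. By Propositions~\ref{trial} and~\ref{tail},
\[
\exp\Bigl(\,\sum_{j\le k}(\lambda\Gamma_j-I_j)\Bigr),\qquad k\ge0,
\]
is a supermartingale in the filtration of the algorithm, with mean at
most one. Here $\lambda>0$ is an absolute constant. By the maximal
inequality,
\[
\lambda\cdot\sum_j\Gamma_j\le2\,h^{-1}(24n)^{2/\alpha}\cdot\Lambda_\ve+v
\]
holds with probability at least $1-e^{-v}$. Every executed step has
$\Gamma_j\ge1$, so the algorithm terminates almost surely. Its cost is
$O(n^3\sum_j\Gamma_j)$. The definition of $h$ and $m\le n^2$ now give
(iii).
\end{proof}

\subsection{Lower Bounds}

\begin{proof}[Proof of Theorem \ref{low}]
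We may assume that $r\ge s$. Moreover, it suffices to consider the first
coordinates $X^1$ and $Y_s^1$ of $X$ and $Y_s$. For a block
$[t,t+\delta]\subseteq[0,1]$ put
\[
\mathcal D_tf=\sum_{i=0}^{r+1}(-1)^i\binom{r+1}{i}\cdot
f\Bigl(t+\frac{i+1}{r+3}\cdot\delta\Bigr).
\]
This functional annihilates polynomials of degree at most $r$. Hence
every spline of degree at most $r$ within distance $\ve$ of $X^1$ has a
knot in $]t,t+\delta[$ whenever $|\mathcal D_tX^1|>2^{r+1}\ve$.

Taylor's formula gives
\[
\mathcal D_tX^1=\delta^s\cdot\int_t^{t+\delta}
k\bigl((v-t)/\delta\bigr)\,dY_s^1(v),
\]
where the bounded function $k$ depends only on $r$ and $s$. It does not
vanish between the last two nodes. Let $\tau$ be the exit time of $Y$
from $U(Y(0))$, and let $\mathcal D_t'$ be the same integral with $a$
and $b$ replaced by $0$ and $I$ after time $\tau$. By \eqref{M}, the
drift contributes $O(\delta^{s+1})$ to $\mathcal D_t'$. The stochastic
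integral in $\mathcal D_t'$ has second moment at least
$c_1\delta^{2\beta}$, by the It\^o isometry, and fourth moment at most
$c_2\delta^{4\beta}$, by the Burkholder--Davis--Gundy inequality. The
Paley--Zygmund inequality provides $c_3,p>0$ such that
\[
\PP\bigl(|\mathcal D_t'|>c_3\delta^\beta\bigr)\ge2p
\]
for all blocks with sufficiently small $\delta$.

Choose $t_0\in\left]0,1\right]$ with $\PP(\tau\le t_0)\le p$, and define
$\delta$ by $c_3\delta^\beta=2^{r+1}\ve$. The interval $[0,t_0]$
contains $\lfloor t_0/\delta\rfloor$ blocks with disjoint interiors.
For small $\ve$, each of them contains a knot in its interior with
probability at least $p$. So the expected number of pieces is at least
$p\cdot\lfloor t_0/\delta\rfloor$, which has order $\ve^{-1/\beta}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Linear growth of $a$ and $b$ implies that $\sup_t|Y(t)|$ has finite
moments of all orders. Hence
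$(\EE\Lambda_\ve^q)^{1/q}=O(1+\ve^{-1/\beta})$ for every
$1\le q<\infty$. By Theorem~\ref{main}.(iii) the same bound holds for
the cost. This gives the statement on exact sampling, with $\ve=\infty$,
and the upper bound for $\comp_r(X,\ve)$. The lower bound follows from
Theorem~\ref{low}, since each piece of the output costs at least one
unit.
\end{proof}

\appendix

\section{Exponential Moments for Rejection Sampling}

Consider independent and identically distributed trials. Each of them
carries a variable $N$ with $\PP(N=k)=2^{-k-1}$ for $k\in\NN_0$, and
each is accepted with probability $1/12$. Acceptance may depend on $N$.
Let $\Gamma$ be the sum of $N+1$ over all trials up to and including the
first accepted one.

\begin{Prop}\label{tail}
There is an absolute constant $\lambda>0$ such that
\[
\EE\exp(\lambda\Gamma-I)\le1
\]
for every $\{0,1\}$-valued random variable $I$ with $\PP(I=1)\ge5/6$.
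\end{Prop}

\begin{proof}
Choose $\lambda>0$ with $\EE e^{2\lambda(N+1)}\le1+1/36$. Let $x$ and
$y$ be the integrals of $e^{2\lambda(N+1)}$ over the events of
acceptance and rejection, respectively. Since $e^{2\lambda(N+1)}\ge1$,
we have $x\le1/12+1/36$ and $y\le11/12+1/36$. Therefore
\[
\EE e^{2\lambda\Gamma}=x/(1-y)\le2 .
\]
Moreover, $\EE e^{-2I}\le1/6+e^{-2}\le1/2$. The Cauchy--Schwarz
inequality completes the proof.
\end{proof}

\end{document}
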